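\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\CC}{{\bf C}}
\newcommand{\FF}{{\bf F}}
\newcommand{\AAA}{{\bf A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ts}{\medskip\noindent{\bf Proof.}\ \ }

\begin{document}

\title[Cocompact complex hyperbolic reflection groups]
{Cocompact complex hyperbolic reflection groups in dimensions five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cocompact lattices in $PU(n,1)$ generated by complex reflections
that have been found so far all have $n\leq 4$. We prove that such lattices
also exist for $n=5$ and $n=6$, by playing Siegel's formula against the
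$L^2$ Hodge index theorem along a flag of subballs.
As an application we obtain compact ball quotients of these dimensions
whose underlying projective varieties are simply connected.
\end{abstract}

\maketitle

Since the work of Mostow \cite{Mo1}, complex reflections have been the
main source of explicit lattices in $PU(n,1)$. Lattices generated by
reflections were found for $n\leq 9$ by Deligne and Mostow
\cite{DM}, \cite{Mo2} and by Thurston \cite{Th}. Others came from the
arrangements of Couwenberg, Heckman and Looijenga \cite{CHL}, and
Allcock \cite{Al1}, \cite{Al2} reached $n=13$; see \cite{BM} for a recent
account. In which dimensions they exist is one of the basic questions of the
subject (\cite{Be}, \cite{MPP}).

For compact quotients much less is known. All the examples above with
$n\geq5$ are defined over the Gaussian or the Eisenstein integers, and so they
have cusps. To our knowledge no cocompact lattice generated by complex
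reflections has been found in any dimension $n\geq 5$. In real hyperbolic space,
by contrast, Bugaenko \cite{Bu} proved in 1984 that the quadratic form
$-\phi z_0^2+z_1^2+\dots+z_n^2$, with $\phi=(1+\sqrt5)/2$, gives a cocompact
reflection group for $n\leq7$. His tool, Vinberg's algorithm, depends on the
fact that real mirrors disconnect the space, which complex mirrors do not.

Our main result (Theorem \ref{main}) is that for $2\leq n\leq 6$ the complex
reflections generate a subgroup of finite index in the unitary group of
$$
-\phi|z_0|^2+|z_1|^2+\dots+|z_{n-1}|^2+(7-n)|z_n|^2
$$
over $\ZZ[e^{2\pi i/5}]$. This gives cocompact reflection lattices in $PU(5,1)$
and $PU(6,1)$.

The proof uses neither a fundamental domain nor a moduli interpretation.
In section \ref{lattices} we choose a flag of subballs, from dimension six down
to dimension one, and in section \ref{groups} we climb it by induction.
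The inductive step is in section \ref{criteria}: a subgroup has finite index
as soon as it acts cocompactly on a hyperplane and the translates of that
hyperplane cross it often enough. This is a form of the weak Lefschetz theorem
of Nori \cite{No}. The $L^2$ approach to that theorem is due to Napier and
Ramachandran \cite{NR}, and Dingoyan \cite{Di} treats compact divisors in
K\"ahler manifolds of infinite volume, which is the setting we need.
The crossings are counted in sections \ref{siegel} and \ref{degrees} with the
formula of Siegel and Weil \cite{We}, in the geometric form familiar from
\cite{KM} and \cite{BH}. We prove both tools in the versions we use, because
the constants matter. Consequences are drawn in section \ref{appl}, and the
numerical data, all of which can be checked by hand, are collected at the end.

We do not determine the index of the reflection subgroup or a set of generators.
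Nor do we decide whether cocompact examples exist for $n\geq7$; section
\ref{seven} shows where our argument stops.

\section{Hermitian lattices}\label{lattices}

\subsection{The fields.}\label{fields}
Let $\zeta=e^{2\pi i/5}$ and
$$
E=\QQ(\zeta),\qquad \cO=\ZZ[\zeta],\qquad F=\QQ(\sqrt5),\qquad \cO_F=\ZZ[\phi].
$$
The discriminants of $E$ and $F$ are $125$ and $5$. The ring $\cO$ is a principal
ideal domain and contains ten roots of unity. We write $\Tr$ for the trace from
$E$ to $F$ and $N$ for the norm from $F$ to $\QQ$. Since
$\Tr\zeta=\phi^{-1}$ is a unit, $\cO$ contains an element of trace $1$.

The only prime of $F$ which ramifies in $E$ is $\gp=(\sqrt5)$. For any other
prime $v$ we put $\chi(v)=1$ if $v$ splits and $\chi(v)=-1$ if $v$ is inert.
The ideals $(2)$ and $(3)$ are primes of $F$, of norms $4$ and $9$, and both
are inert in $E$. We shall need the classical value
$$
\zeta_F(2)=\frac{2\pi^4}{75\sqrt5}=1.1616\ldots
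$$

\subsection{Admissible lattices.}
Let $Z$ be a free $\cO$-module of rank $m\geq2$ with an $\cO$-valued Hermitian
form $h$, linear in the first variable. We call $Z$ {\it admissible} if $h$ has
signature $(m-1,1)$ for the inclusion $E\subset\CC$ and is positive definite at
the other infinite place. We call $h(y,y)$ the norm of $y$, and $Z^*$ denotes
the dual lattice.

The negative lines in $Z\otimes_\cO\CC$ form a ball $B(Z)$ of dimension $m-1$.
A vector $y$ of positive norm defines a hyperplane $y^\perp\subset B(Z)$.
The isometry group $U(Z)$ is a lattice in $U(m-1,1)$, and it is cocompact because
$h$ is definite at one place (\cite{PR}, Chapter 4).

\subsection{Roots and reflections.}\label{roots}
A {\it root} of $Z$ is a vector of norm $1$ or $2$. A root $y$ defines a complex
reflection in $U(Z)$, with mirror $y^\perp$:
$$
s_y(z)=z-(1+\zeta)h(z,y)y\quad\text{if } h(y,y)=1,\qquad
s_y(z)=z-h(z,y)y\quad\text{if } h(y,y)=2.
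$$
The orders are $10$ and $2$ respectively. These reflections generate a normal
subgroup $W(Z)$ of $U(Z)$. We say that $Z$ is {\it reflective} if $W(Z)$ has
finite index in $U(Z)$.

A root of an admissible sublattice $Z'\subset Z$ is also a root of $Z$. Hence
$W(Z')$ extends to a subgroup of $W(Z)$ which preserves $B(Z')$.

\subsection{The degree of a sum of hyperplanes.}\label{degree}
Let $B$ be a ball of dimension $d\geq1$, and let $\cL$ be the tautological line
bundle on $B$, with the metric $-h$. Its Chern form is the invariant K\"ahler form
$$
\omega=-\frac{i}{2\pi}\,\partial\bar\partial\log(1-|z|^2).
$$
The canonical bundle has Chern form $(d+1)\omega$. The normal bundle of a
hyperplane $y^\perp$ is $\cL^{-1}\otimes\CC y$, so its Chern form is $-\omega$.

Let $\cD$ be a locally finite sum of hyperplanes, with multiplicities, which is
invariant under a cocompact lattice $\Gamma\subset U(d,1)$. After passing to
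a subgroup of finite index, we may assume that $\Gamma$ is torsion free. We define
$$
\deg\cD=\int_{\Gamma\backslash\cD}\omega^{d-1}\ \Big/\ \int_{\Gamma\backslash B}\omega^d .
$$
This number does not change when $\Gamma$ is replaced by a subgroup of finite index.

\subsection{The lattices $L_n$.}
For $2\leq n\leq6$ let $L_n=\cO^{n+1}$, with the form
$$
h(z,z)=-\phi|z_0|^2+|z_1|^2+\dots+|z_{n-1}|^2+(7-n)|z_n|^2 .
$$
The conjugate of $-\phi$ is $\phi^{-1}>0$, so $L_n$ is admissible. The lattice
$L_6$ is self-dual, and we denote its standard basis by $e_0,\ldots,e_6$.

\subsection{A flag in $L_6$.}\label{flag}
Consider the vectors
$$
x_i=e_i-e_{i+1}\quad(1\leq i\leq4),\qquad
x_5=\bigl(\phi^2(1-\zeta^2),\ \phi,\ \phi,\ \phi^2,\ \phi^2,\ \phi^2,\ \phi(2+\zeta)\bigr).
$$
For $0\leq k\leq5$ let $K_k$ be the span of $x_1,\ldots,x_k$, let $Z_k$ be its
orthogonal complement in $L_6$, and put $B_k=B(Z_k)$. Thus $Z_k$ is admissible
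of rank $7-k$, and $B_k$ is a hyperplane in $B_{k-1}$.

We check in \ref{x5} that each $K_k$ is primitive in $L_6$, and that the Gram
matrix of $x_1,\ldots,x_k$ is the Cartan matrix of $A_k$ for $k\leq4$ and of $D_5$
for $k=5$. Its determinant $d_k$ is therefore given by
$$
d_0=1,\quad d_1=2,\quad d_2=3,\quad d_3=4,\quad d_4=5,\quad d_5=4.
$$
As $L_6$ is self-dual, the orthogonal projections map $L_6$ onto $K_k^*$ and onto
$Z_k^*$, and
$$
Z_k^*/Z_k\cong K_k^*/K_k\cong\cO/d_k\cO .
$$
So $Z_k$ is self-dual at the primes not dividing $d_k$, and
$|N(\det Z_k)|=d_k^2$. For $k\leq4$ the vectors $e_0$, $e_{k+2},\ldots,e_6$ and
$e_1+\dots+e_{k+1}$ are an orthogonal basis of $Z_k$, which shows that
$$
Z_k\cong L_{6-k}\qquad(0\leq k\leq4).
$$

\section{The reflection groups}\label{groups}

\subsection{}
We now state the main result and deduce it from two criteria for finite index,
proved in section \ref{criteria}, and two computations of degrees, carried out
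in section \ref{degrees}.

\subsection{Theorem.}\label{main}
For $2\leq n\leq6$ the lattice $L_n$ is reflective. Thus the complex reflections
in the roots of $L_n$ generate a cocompact lattice in $U(n,1)$.

\ts
We show by descending induction on $k$ that $Z_k$ is reflective.

The ball $B_5$ has dimension one. By Proposition \ref{bottom} the mirrors of the
roots of norm $1$ in $Z_5$ form a divisor of degree $1/4$. Since $1/4>2/9$,
Proposition \ref{curve} shows that $Z_5$ is reflective.

Let $1\leq k\leq5$ and assume that $Z_k$ is reflective. By \ref{roots} the
stabilizer of $B_k$ in $W(Z_{k-1})$ acts cocompactly on $B_k$. By Proposition
\ref{steps} the other translates of $B_k$ under $W(Z_{k-1})$ cut out a divisor of
degree greater than $1$ on $B_k$. Now Proposition \ref{hodge}, applied to
$$
\Gamma=U(Z_{k-1}),\qquad\Delta=W(Z_{k-1}),\qquad H=B_k,
$$
shows that $Z_{k-1}$ is reflective. The theorem follows because $L_n\cong Z_{6-n}$.
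\qed

\section{Two criteria for finite index}\label{criteria}

\subsection{Proposition.}\label{hodge}
Let $\Gamma\subset U(d,1)$ be a cocompact lattice, with $d\geq2$, and let
$\Delta\subset\Gamma$ be a subgroup. Let $H\subset B$ be a hyperplane whose
stabilizer in $\Delta$ acts cocompactly on $H$, and consider the divisor
$$
\cD=\sum_{H'\in\Delta H,\ H'\neq H}H'\cap H
$$
on $H$. If $\deg\cD>1$, then $\Delta$ has finite index in $\Gamma$.

\ts
The orbit $\Delta H$ is locally finite, since $\Delta$ acts properly on $B$ and
the stabilizer of $H$ is cocompact on $H$. So $\cD$ and its degree are defined.

Choose a torsion free normal subgroup $\Gamma_0$ of finite index in $\Gamma$, and
put $\Delta_0=\Delta\cap\Gamma_0$ and $X=\Delta_0\backslash B$. Assume that
$\Delta$ has infinite index. Then $X$ is a complete K\"ahler manifold of infinite
volume.

The set $\Delta H$ is a finite union of $\Delta_0$-orbits, with representatives
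$H_1,\ldots,H_r$. The quotient $M_i$ of $H_i$ by its stabilizer in $\Delta_0$ is
compact. Hence the image of $\bigcup_{H'\in\Delta H}H'$ is a compact reduced divisor
$D\subset X$, whose normalization is the disjoint union of the $M_i$. Give the line
bundle of $D$ a metric for which its canonical section has length $1$ outside a
compact set. The Chern form $\alpha$ is then a closed real $(1,1)$-form with compact
support. We compute the sign of
$$
I=\int_X\alpha^2\wedge\omega^{d-2}
$$
in two ways.

The Poincar\'e--Lelong formula gives $I=\sum_i\int_{M_i}\alpha\wedge\omega^{d-2}$.
The pull-back to $M_i$ of the line bundle of $D$ is the tensor product of two
bundles. One is the normal bundle of $H_i$, with Chern form $-\omega$. The other
is the line bundle of the divisor cut out on $H_i$ by the other members of
$\Delta H$, and this divisor is a translate of $\cD$. Therefore
$$
I=(\deg\cD-1)\sum_i\int_{M_i}\omega^{d-1}>0 .
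$$

On the other hand, as $X$ is complete and $\alpha$ is closed, the $L^2$ Hodge
decomposition (\cite{dR}, Chapter V) gives $\alpha=\eta+\beta$. Here $\eta$ is a
closed harmonic $L^2$ form, and $\beta$ is an $L^2$ limit of differentials of
compactly supported forms. By Stokes' theorem
$\int_X\beta\wedge\gamma\wedge\omega^{d-2}=0$ for every closed square integrable
$2$-form $\gamma$. Thus
$$
I=\int_X\eta^2\wedge\omega^{d-2}.
$$
The K\"ahler Laplacian is real, preserves types, and commutes with contraction
by $\omega$. So $\eta$ is a real $(1,1)$-form, and its contraction with $\omega$
is a harmonic $L^2$ function. On a complete manifold such a function is constant,
and here it is zero because the volume is infinite. Hence $\eta$ is primitive, and
the pointwise Hodge--Riemann relation gives $\eta^2\wedge\omega^{d-2}\leq0$.
It follows that $I\leq0$, a contradiction.
\qed

\subsection{Proposition.}\label{curve}
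Let $Z$ be an admissible lattice of rank $2$, and let $\cP\subset B(Z)$ be the
set of mirrors of the roots of norm $1$, each counted once.
If $\deg\cP>2/9$, then $Z$ is reflective.

\ts
The group $U(Z)$ maps with finite kernel onto a cocompact Fuchsian group $\Gamma$.
Let $a$ be the integral of $\omega$ over the orbifold $\Gamma\backslash B(Z)$.
The Euler characteristic of this orbifold is $-2a$.

The set $\cP$ maps to finitely many cone points. Their orders $c_1,\ldots,c_r$ are
multiples of $10$, and $\sum 1/c_i=a\deg\cP$. Divide $\Gamma$ by the normal
subgroup generated by the rotations of order $10$ about the points of $\cP$; this
subgroup lies in the image of $W(Z)$. The quotient is the fundamental group of the
orbifold obtained by replacing each $c_i$ with $c_i/10$. Its Euler characteristic is
$$
-2a+\sum_i\Bigl(\frac{10}{c_i}-\frac1{c_i}\Bigr)=a\,(9\deg\cP-2)>0 .
$$
A closed $2$-orbifold of positive Euler characteristic has finite fundamental
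group.
\qed

\section{Siegel's formula}\label{siegel}

\subsection{Local densities.}
Let $Z$ be admissible of rank $m$, let $\mu\in Z^*$, and let $\nu\in F$ be totally
positive with $\nu\equiv h(\mu,\mu)\bmod\cO_F$. We consider the divisor
$$
\cD(\mu,\nu)=\sum_{y\in\mu+Z,\ h(y,y)=\nu}y^\perp
$$
on $B(Z)$. The sum is over vectors, so a hyperplane may occur several times.

Let $v$ be a prime of $F$, let $\gm$ be the maximal ideal of $\cO_{F,v}$, and let
$q$ be the order of the residue field. With respect to the Haar probability measure
on $\mu+Z_v$ we define
$$
\delta_v=\lim_{j\to\infty}q^{\,j}\cdot
{\rm Prob}\{y\in\mu+Z_v:\ h(y,y)\equiv\nu\bmod\gm^j\}.
$$
We also put
$$
a_m=\frac{\sqrt5\,(2\pi)^{2m}}{(m-1)!^2\;125^{m/2}},\qquad
\text{so that}\quad a_2=24\,\zeta_F(2).
$$

\subsection{Proposition.}\label{formula}
With this notation,
$$
\deg\cD(\mu,\nu)=a_m\,\frac{N(\nu)^{m-1}}{|N(\det Z)|}\,\prod_v\delta_v .
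$$

\ts
Let $V=Z\otimes_\cO E$ and $G=SU(V)$, and let $Y\subset V$ be the $F$-variety
$h(y,y)=\nu$. It has points over every completion of $F$, hence over $F$, by the
Hasse--Minkowski theorem. By Witt's theorem $G$ is transitive on its rational and on
its adelic points. The stabilizer of a point is a special unitary group, trivial if
$m=2$. Special unitary groups have Tamagawa number $1$, and unfolding gives
Siegel's mean value formula (\cite{We}, Chapter IV):
$$
\int_{G(F)\backslash G(\AAA)}\ \sum_{y\in Y(F)}f(g^{-1}y)\,dg=\int_{Y(\AAA)}f .
$$
The measure on $Y(\AAA)$ is the quotient, via $h$, of the Tamagawa measures on
$V_\AAA$ and on $\AAA=\AAA_F$.

We take $f$ to be a product of characteristic functions. At the finite places we
use $\mu+Z_v$, and at the definite place we use the whole sphere. At the remaining
place we choose coordinates in which $h=-|y_0|^2+|y_1|^2+\dots+|y_{m-1}|^2$, and we
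use the set $|y_0|^2\leq\nu t$, with $t>0$. In the metric with K\"ahler form
$\pi\omega$, this condition says that $y^\perp$ passes within distance $\rho$ of the
origin, where $\sinh^2\rho=t$. We compare the two sides as $t\to0$.

Choose a compact open subgroup of the finite adelic points of $G$ which preserves
the coset, and whose intersection $\Gamma$ with $G(F)$ is torsion free. The group
$G$ is simply connected and is noncompact at one infinite place, so it has strong
approximation (\cite{PR}, Theorem 7.12). The left side is therefore the average,
over $x\in\Gamma\backslash B(Z)$, of the number of hyperplanes of $\cD(\mu,\nu)$ within
distance $\rho$ of $x$. This is the total volume of the tubes of radius $\rho$ about
$\Gamma\backslash\cD(\mu,\nu)$, divided by the volume of $\Gamma\backslash B(Z)$.
With $d=m-1$, it is asymptotic to
$$
\pi t\cdot
\frac{\int_{\Gamma\backslash\cD(\mu,\nu)}(\pi\omega)^{d-1}/(d-1)!}
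{\int_{\Gamma\backslash B(Z)}(\pi\omega)^d/d!}
=t\,(m-1)\deg\cD(\mu,\nu).
$$

For the right side, use twice the Lebesgue measure on each orthonormal complex
coordinate. The sphere of norm $c$ in a definite space $\CC^r$ then has measure
$(2\pi)^rc^{r-1}/(r-1)!$. If $\nu'$ is the conjugate of $\nu$, the two infinite places
contribute
$$
\frac{(2\pi)^m\nu'^{\,m-1}}{(m-1)!}\qquad\text{and}\qquad
2\pi\nu t\cdot\frac{(2\pi)^{m-1}\nu^{m-2}}{(m-2)!}\,(1+O(t)).
$$
The covolumes of $Z$ and of $\cO_F$ at infinity are $125^{m/2}|N(\det Z)|$ and
$\sqrt5$, and the volumes of their profinite completions are the reciprocals of these
numbers. So the finite places contribute
$$
\sqrt5\cdot125^{-m/2}\,|N(\det Z)|^{-1}\prod_v\delta_v .
$$
Equating the coefficients of $t$ gives the formula.
\qed

\subsection{Lemma.}\label{local}
The local densities satisfy the following.
\begin{enumerate}
\item Let $v\neq\gp$, assume that $Z_v$ is self-dual, and put $\epsilon=\chi(v)^m$.
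If $\nu$ is a unit at $v$, then $\delta_v=1-\epsilon q^{-m}$. Otherwise
$\delta_v\geq(1-\epsilon q^{-m})(1+\epsilon q^{1-m})$.
\item Assume that $Z_\gp$ is self-dual. If $m\geq4$, then $\delta_\gp\geq4/5$.
If $m=2$, if $\nu$ is a unit at $\gp$, and if the quadratic form on
$Z/(1-\zeta)Z\cong\FF_5^2$ is anisotropic, then $\delta_\gp=6/5$.
\item Let $m=2$ and $\mu=0$. If $v$ is inert, if $\nu$ is a unit at $v$, and if $h$
has rank one modulo $v$, then $\delta_v=1+q^{-1}$.
\item Let $d$ be an integer divisible by $v$. If $d\mu\in Z$ and $d\nu$ is a unit
at $v$, then $\delta_v=1$.
\end{enumerate}

\ts
All four statements come from the identity
$$
h(y+sw,y+sw)=h(y,y)+s\Tr h(y,w)+s^2h(w,w)\qquad(s\in\cO_{F,v}).
$$

In the first three cases $\mu\in Z_v$. Call $y\in Z_v$ regular if $\Tr h(y,w)$ is a
unit for some $w\in Z_v$. This depends only on the class of $y$ modulo $\gm Z_v$.
Letting $s$ run through $\gm$, we see that on a regular class the norm is uniformly
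distributed over $h(y,y)+\gm$. Hence $\delta_v\geq q^{1-2m}r$, where $r$ is the number
of regular classes of norm $\nu$ modulo $\gm$. Equality holds if $\nu$ is a unit,
since all classes of unit norm are regular.

In case (1) every nonzero class is regular. The standard counts for Hermitian forms
over $\FF_{q^2}$, and for the pairing on $\FF_q^m\times\FF_q^m$ in the split case, give
$r=q^{m-1}(q^m-\epsilon)$ if $\nu$ is a unit, and $r=(q^m-\epsilon)(q^{m-1}+\epsilon)$
if it is not.

In case (2) we have $r=5^mr'$, where $r'$ counts the nonzero vectors of norm $\nu$ in
the nondegenerate quadratic space $Z/(1-\zeta)Z$ over $\FF_5$. For even $m$ we have
$r'\geq5^{m-1}-4\cdot5^{m/2-1}-1$, and for odd $m$ we have
$r'\geq5^{m-1}-5^{(m-1)/2}$. Both bounds are at least $4\cdot5^{m-2}$ when $m\geq4$.
An anisotropic plane takes each nonzero value six times.

In case (3) we have $r=(q+1)q^2$.

In case (4) choose $\theta\in\cO$ of trace $1$ and let $w=\theta d\mu\in Z$. For all
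$y\in\mu+Z_v$ we have $h(y,d\mu)\equiv d\nu\bmod d$, so $\Tr h(y,w)$ is a unit, while
$h(w,w)$ is divisible by $d$. Thus $s\mapsto h(y+sw,y+sw)$ is an isometry of
$\cO_{F,v}$ onto $\nu+\cO_{F,v}$. The norm is therefore uniformly distributed over
$\nu+\cO_{F,v}$, and $\delta_v=1$.
\qed

\section{The degrees along the flag}\label{degrees}

\subsection{The lattice $Z_5$ at the primes $2$ and $\gp$.}\label{z5}
Since $Z_5^*/Z_5\cong\cO/4\cO$ is cyclic, the form $h$ has rank one on $Z_5/2Z_5$.

At $\gp$ the lattice $L_6$ is the orthogonal sum of $K_5$ and $Z_5$. So the
determinant of the quadratic plane $Z_5/(1-\zeta)Z_5$ is $-\phi/4$, up to squares.
As $\phi\equiv3\bmod\gp$ is not a square in $\FF_5$, this plane is anisotropic.

\subsection{Proposition.}\label{bottom}
The mirrors of the roots of norm $1$ in $Z_5$, each counted once, form a divisor of
degree $1/4$ on $B_5$.

\ts
We apply Proposition \ref{formula} with $m=2$, $\mu=0$ and $\nu=1$. By \ref{z5} and
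Lemma \ref{local} we have $\delta_{(2)}=5/4$ and $\delta_\gp=6/5$, while
$\delta_v=1-q^{-2}$ at all other primes. Hence
$$
\deg\cD(0,1)=\frac{a_2}{16}\cdot\frac1{\zeta_F(2)}\cdot
\frac{5/4}{1-4^{-2}}\cdot\frac{6/5}{1-5^{-2}}
=\frac{24}{16}\cdot\frac43\cdot\frac54=\frac52 .
$$
If two roots $y$ and $cy$ of norm $1$ have the same mirror, then $c=h(cy,y)\in\cO$
and $c\bar c=1$, so $c$ is a root of unity. Thus each mirror occurs ten times in
$\cD(0,1)$.
\qed

\subsection{Proposition.}\label{steps}
Let $1\leq k\leq5$, and let $R_k$ be the set of $y\in Z_{k-1}$ with $h(y,y)=2$ and
$h(y,x_k)=1$. The hyperplanes $s_y(B_k)$ of $B_{k-1}$, for $y\in R_k$, are pairwise
distinct and different from $B_k$. The divisor
$$
\sum_{y\in R_k}s_y(B_k)\cap B_k
$$
on $B_k$ has degree $\sigma_k>1$.

\ts
Let $p$ be the orthogonal projection of $x_k$ to $Z_{k-1}\otimes E$. Then
$B_k=p^\perp$ in $B_{k-1}$, and $t=h(p,p)=d_k/d_{k-1}$. Note that $t\neq1$.

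The projection $L_6\to K_k^*$ is onto, so there is a $y_0\in Z_{k-1}$ with
$h(y_0,x_k)=1$. Its projection to $Z_k^*$ is $\mu=y_0-p/t$, and $d_k\mu\in Z_k$.
The map $y\mapsto y'=y-p/t$ is a bijection from $R_k$ onto the set of vectors in
$\mu+Z_k$ of norm
$$
\nu_k=2-\frac{d_{k-1}}{d_k},\qquad\text{that is,}\qquad
(\nu_1,\ldots,\nu_5)=\Bigl(\frac32,\ \frac43,\ \frac54,\ \frac65,\ \frac34\Bigr).
$$
For $y\in R_k$ we have
$$
s_y(p)=p-y=(1-t^{-1})\,p-y' .
$$
Since $t\neq1$, the line spanned by $s_y(p)$ determines $y'$. Since $y'\neq0$, it is
not the line spanned by $p$. This proves the first assertion. Moreover
$s_y(B_k)\cap B_k$ is the hyperplane $y'^\perp$ of $B_k$, so our divisor is
$\cD(\mu,\nu_k)$. With $m=7-k$, Proposition \ref{formula} gives
$$
\sigma_k=b_k\prod_v\delta_v,\qquad\text{where}\quad
b_k=\frac{a_m\,\nu_k^{2m-2}}{d_k^2}.
$$
The integers $d_k$ and $d_k\nu_k$ are coprime, so $\delta_v=1$ at the primes dividing
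$d_k$, by Lemma \ref{local}(4). At all other primes $Z_k$ is self-dual.

Suppose first that $k\leq4$, so that $m\geq3$. By Lemma \ref{local}(1) we have
$\delta_v\geq1-q^{-2}$ for $v\neq\gp$, except that a second factor $1-q^{-2}$ may be
needed at $(2)$ and at $(3)$. At $\gp$ we have $\delta_\gp\geq4/5$ for $k\leq3$, by
Lemma \ref{local}(2), and $\delta_\gp=1$ for $k=4$. Therefore
$$
\prod_v\delta_v\geq\frac1{\zeta_F(2)}\cdot\frac{15}{16}\cdot\frac{80}{81}\cdot\frac45>0.6 .
$$
The table in \ref{table} shows that $b_k>2$, hence $\sigma_k>1$.

Finally let $k=5$, so that $m=2$ and $\nu_5=3/4$. Here $\delta_{(2)}=1$, and
$\delta_\gp=6/5$ by \ref{z5}. By Lemma \ref{local}(1) we have
$\delta_{(3)}\geq(1-9^{-2})\cdot10/9$, and $\delta_v=1-q^{-2}$ at the remaining primes.
Thus
$$
\sigma_5\geq24\cdot\frac{9}{16}\cdot\frac1{16}\cdot\frac{16}{15}\cdot\frac54\cdot\frac{10}9
=\frac54 .
$$
\qed

\section{Applications}\label{appl}

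\subsection{Corollary.}
For $n=5$ and $n=6$ there is a cocompact lattice in $PU(n,1)$ which is generated by
finitely many complex reflections.

\ts
By Theorem \ref{main} the image of $W(L_n)$ in $PU(n,1)$ is a cocompact lattice. It
is generated by reflections and it is finitely generated, so finitely many of these
reflections suffice.
\qed

\subsection{Corollary.}
For $2\leq n\leq6$ the compact ball quotient $W(L_n)\backslash B(L_n)$ is a simply
connected normal projective variety of dimension $n$.

\ts
It is the quotient by a finite group of a compact manifold with ample canonical
bundle, so it is normal and projective. By Armstrong's theorem \cite{Ar}, its
fundamental group is the quotient of the acting group by the subgroup generated by
the elements which have a fixed point in the ball. This subgroup contains all
reflections.
\qed

\subsection{Dimension seven.}\label{seven}
For the self-dual form $-\phi|z_0|^2+|z_1|^2+\dots+|z_7|^2$ one may try to start the
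flag with the same roots $x_1$ and $x_2$. The numbers which replace $b_1$ and $b_2$ are
then about $0.96$ and $0.59$, and Proposition \ref{hodge} no longer applies in the
same way. Since that proposition gives only a sufficient condition, this does not
show that the form fails to be reflective. For comparison, compact Coxeter polytopes
do not exist in real hyperbolic spaces of dimension at least $30$ \cite{Vi}. We do not
know whether there is such a bound for cocompact complex hyperbolic reflection groups.

\section{Appendix}

\subsection{The root $x_5$.}\label{x5}
We have $|1-\zeta^2|^2=2+\phi$ and $|2+\zeta|^2=3+2\phi$. Using $\phi^2=\phi+1$ we find
$$
h(x_5,x_5)=-\phi^5(2+\phi)+2\phi^2+3\phi^4+\phi^2(3+2\phi)
=-(18\phi+11)+(18\phi+13)=2 .
$$
Further, $h(x_5,x_2)=\phi-\phi^2=-1$, and $x_5$ is orthogonal to $x_1$, $x_3$ and $x_4$.
So $x_1,\ldots,x_4$ form a diagram of type $A_4$, and attaching $x_5$ to $x_2$ gives
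the diagram $D_5$.

The sublattices $K_1,\ldots,K_4$ are clearly primitive. The quotient $L_6/K_4$ is free,
with coordinates $z_0$, $z_1+\dots+z_5$ and $z_6$. The first and last coordinates of
$x_5$ have absolute norms $5$ and $11$, so they are coprime. Hence the image of $x_5$ in
$L_6/K_4$ is primitive, and $K_5$ is primitive in $L_6$.

\subsection{Table.}\label{table}
With $\kappa=4\pi^2/\sqrt{125}=3.5310\ldots$ we have $a_m=\sqrt5\,\kappa^m/(m-1)!^2$.
The last two columns are lower bounds.
$$
\begin{array}{|c|c|c|c|c|c|c|}
\hline
k&K_k&m&d_k&\nu_k&a_m&b_k\\
\hline
1&A_1&6&2&3/2&0.30&4.3\\
2&A_2&5&3&4/3&2.13&2.3\\
3&A_3&4&4&5/4&9.65&2.3\\
4&A_4&3&5&6/5&24.6&2.04\\
\hline
\end{array}
$$

\subsection{A check on the constants.}
This comparison is not used in the proofs. For the self-dual form
$-\phi|z_0|^2+|z_1|^2$, Proposition \ref{formula} gives the degrees
$$
\frac{24}{10}\cdot\frac54=3\qquad\text{and}\qquad
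\frac{24}{10}\cdot4\cdot\frac54\cdot\frac54=15
$$
for the mirrors of the roots of norm $1$ and of norm $2$. The triangle group
$(2,3,10)$, which is arithmetic over $F$, has $\int\omega=1/30$. Its fixed points of
orders $10$ and $2$ therefore have degrees $30/10=3$ and $30/2=15$, the same two numbers.

\begin{thebibliography}{MPP}

\bibitem[Al1]{Al1} D. Allcock,
{\it New complex- and quaternion-hyperbolic reflection groups},
Duke Math. J. {\bf 103} (2000), 303--333.

\bibitem[Al2]{Al2} D. Allcock,
{\it The Leech lattice and complex hyperbolic reflections},
Invent. Math. {\bf 140} (2000), 283--301.

\bibitem[Ar]{Ar} M. A. Armstrong,
{\it The fundamental group of the orbit space of a discontinuous group},
Proc. Cambridge Philos. Soc. {\bf 64} (1968), 299--301.

\bibitem[BM]{BM} T. Basak, J. McCammond,
{\it Lorentzian lattices from graphs}, arXiv:2611.35602.

\bibitem[Be]{Be} M. Belolipetsky,
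{\it Arithmetic hyperbolic reflection groups},
Bull. Amer. Math. Soc. {\bf 53} (2016), 437--475.

\bibitem[BH]{BH} J. H. Bruinier, B. Howard,
{\it Arithmetic volumes of unitary Shimura varieties}, arXiv:2105.11274.

\bibitem[Bu]{Bu} V. O. Bugaenko,
{\it Groups of automorphisms of unimodular hyperbolic quadratic forms over the ring
$\ZZ[(\sqrt5+1)/2]$}, Moscow Univ. Math. Bull. {\bf 39} (1984), 6--14.

\bibitem[CHL]{CHL} W. Couwenberg, G. Heckman, E. Looijenga,
{\it Geometric structures on the complement of a projective arrangement},
Publ. Math. IH\'ES {\bf 101} (2005), 69--161.

\bibitem[DM]{DM} P. Deligne, G. D. Mostow,
{\it Monodromy of hypergeometric functions and non-lattice integral monodromy},
Publ. Math. IH\'ES {\bf 63} (1986), 5--89.

\bibitem[Di]{Di} P. Dingoyan,
{\it A factorisation theorem for curve with vanishing self-intersection},
arXiv:1405.3593.

\bibitem[KM]{KM} S. Kudla, J. Millson,
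{\it Intersection numbers of cycles on locally symmetric spaces and Fourier
coefficients of holomorphic modular forms in several complex variables},
Publ. Math. IH\'ES {\bf 71} (1990), 121--172.

\bibitem[MPP]{MPP} A. Mark, J. Paupert, D. Polletta,
{\it Picard modular groups generated by complex reflections}, arXiv:2112.07797.

\bibitem[Mo1]{Mo1} G. D. Mostow,
{\it On a remarkable class of polyhedra in complex hyperbolic space},
Pacific J. Math. {\bf 86} (1980), 171--276.

\bibitem[Mo2]{Mo2} G. D. Mostow,
{\it Generalized Picard lattices arising from half-integral conditions},
Publ. Math. IH\'ES {\bf 63} (1986), 91--106.

\bibitem[NR]{NR} T. Napier, M. Ramachandran,
{\it The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of
K\"ahler manifolds}, J. Amer. Math. Soc. {\bf 11} (1998), 375--396.

\bibitem[No]{No} M. V. Nori,
{\it Zariski's conjecture and related problems},
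Ann. Sci. \'Ecole Norm. Sup. {\bf 16} (1983), 305--344.

\bibitem[PR]{PR} V. Platonov, A. Rapinchuk,
{\it Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[dR]{dR} G. de Rham,
{\it Differentiable manifolds}, Grundlehren {\bf 266}, Springer, 1984.

\bibitem[Th]{Th} W. P. Thurston,
{\it Shapes of polyhedra and triangulations of the sphere},
Geom. Topol. Monogr. {\bf 1} (1998), 511--549.

\bibitem[Vi]{Vi} E. B. Vinberg,
{\it Absence of crystallographic groups of reflections in Lobachevskii spaces of large
dimension}, Trudy Moskov. Mat. Obshch. {\bf 47} (1984), 68--102.

\bibitem[We]{We} A. Weil,
{\it Adeles and algebraic groups}, Progress in Math. {\bf 23}, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
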